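\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\dc{{\downarrow}}
\newcommand\lang{\mathcal{L}}
\newcommand\sem[1]{\llbracket #1\rrbracket}
\newcommand\ev[1]{\langle #1\rangle}
\newcommand\push{\mathrm{push}}
\newcommand\pop{\mathrm{pop}}
\newcommand\rew{\mathrm{rew}}
\newcommand\sub{\mathrm{sub}}
\newcommand\dep{\mathrm{depth}}
\newcommand\args{\mathrm{args}}
\newcommand\J{\mathcal{J}}

\title{The Size of Downward Closures of\\ Higher-Order Pushdown Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a nondeterministic finite automaton for the downward closure of an order-$n$ pushdown automaton can be constructed in $(2n-1)$-fold exponential time, and that this is optimal for every $n$.
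Tight bounds were previously known only for $n\le2$.
It follows that comparing such downward closures is co-$(2n-1)$-NEXP-complete.
We also show that the result fails for recursion schemes without the safety constraint.
Their downward closures have non-elementary size at order $6$, and admit no primitive recursive bound when the order is not fixed.
\end{abstract}

\section{Introduction}

Mandel, Mascle and Zetzsche~\cite{MMZ} recently determined the cost of computing the downward closure of an indexed language.
The downward closure $\dc\lang$ consists of the words obtained by deleting letters from words of $\lang$.
It is always regular~\cite{Haines}, so it can replace an infinite-state component of a system whose messages may be lost.
The cost of the resulting analysis depends on the size of an automaton for $\dc\lang$.

The usual models for components with higher-order recursion are \emph{higher-order pushdown automata} (HOPDA, or $n$-PDA at order $n$) and the more general \emph{recursion schemes}.
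HOPDA correspond to the schemes that satisfy a constraint called \emph{safety}.
Downward closures were shown to be computable for $2$-PDA by Zetzsche~\cite{Z15}, for all HOPDA by Hague, Kochems and Ong~\cite{HKO}, and for all schemes by Clemente \emph{et al.}~\cite{CPSW}.
These algorithms enumerate candidates and test them by solving the diagonal problem.
The complexity of that problem is known~\cite{Parys}, but this does not bound the enumeration.
At order $2$ the question has been settled for nondeterministic finite automata (NFA), and for deterministic ones (DFA).

\begin{theorem}[\cite{MMZ}]
An NFA for the downward closure of an indexed language can be computed in triply exponential time, and a DFA in quadruply exponential time. Both bounds are optimal.
\end{theorem}

For $n\ge3$ we know of no earlier upper bound, primitive recursive or otherwise.
The general lower bound was $n$-fold exponential~\cite{Z16}.
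In this work we settle every order.
Let $\exp_0(N)=N$ and $\exp_{k+1}(N)=2^{\exp_k(N)}$.

\begin{theorem}[Downward Closures]\label{thm:main}
Fix $n\ge1$. Given an $n$-PDA $P$, an NFA for $\dc\lang(P)$ can be computed in time $\exp_{2n-1}(|P|^{O(1)})$.
There are $n$-PDA of size $N^{O(1)}$ for which every such NFA has more than $\exp_{2n-1}(N)$ states.
\end{theorem}

\begin{corollary}[Determinism and Comparisons]\label{cor:main}
Fix $n\ge1$.
\begin{enumerate}
\item A DFA for the downward closure of an $n$-PDA can be computed in $2n$-fold exponential time, and $2n$-fold exponentially many states may be necessary.
\item Inclusion and equivalence of downward closures of $n$-PDA are co-$(2n-1)$-NEXP-complete.
\end{enumerate}
\end{corollary}

Safety does not affect the complexity of emptiness or of the diagonal problem, so one might expect Theorem~\ref{thm:main} to hold for all schemes.
It does not.
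Let $A_1(N)=2^N$, and let $A_{i+1}(N)=A_i^{N}(2)$ be the result of applying $A_i$ to $2$ a total of $N$ times.

\begin{theorem}[Recursion Schemes]\label{thm:unsafe}
Fix $i\ge1$. There are word-generating recursion schemes of order $2i+4$ and size $N^{O(1)}$ for which every NFA for the downward closure has more than $A_{i+1}(N)$ states.
There is no elementary bound at order $6$, and no primitive recursive bound for all orders together.
\end{theorem}

In Section~\ref{sec:upper} we obtain the upper bound by removing one order at a time.
The reduction rests on a pumping lemma that can be applied at many overlapping places of a term at once.
We prove this lemma in Section~\ref{sec:pump}, and the correctness of the reduction in Section~\ref{sec:correct}.
Section~\ref{sec:lower} contains the lower bounds for HOPDA, and Section~\ref{sec:unsafe} those for schemes.

Several ingredients come from earlier work.
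Replacing stacks by bounded summaries, organised by depth in a finite monoid, is the method of~\cite{MMZ} at order $2$, which builds on~\cite{GMT,Jecker}.
Our top-down division of trees follows the idea of Colcombet's deterministic splits~\cite{Colcombet}.
The terms we use to represent HOPDA go back to Damm and Goerdt~\cite{Damm,DG}.
The proof of Theorem~\ref{thm:unsafe} uses a final audit of stored names.
This device appears in Uezato's proof that schemes can generate non-context-sensitive languages~\cite{Uezato}.
We nest it, and use each audited store as the clock of a larger one.

\section{Preliminaries}

\subsection{Downward Closures}

We write $w\le w'$ when $w$ is obtained from $w'$ by deleting letters, and $\dc\lang=\{w\mid w\le w'\in\lang\}$.
We use two known results.
An NFA for the downward closure of a context-free grammar can be computed in exponential time~\cite[Corollary 6]{BLS}.
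Inclusion and equivalence of the downward closures of two NFA are in coNP~\cite{BLS,KNS}.

\subsection{Trees and Monoids}

Trees are finite and have the root at the top.
We write $u<v$ when $u$ is a proper ancestor of $v$.
Suppose the edges carry values in a finite monoid $S$, and let $\mu(u,v)$ be the product along the path from $u$ to $v$.

\begin{definition}[Windows]
An \emph{$r$-window} is a sequence $v_0<\dots<v_r$ such that all $\mu(v_{i-1},v_i)$ are the same idempotent, called its \emph{value}.
The $v_i$ are its \emph{boundaries}, and the paths between consecutive boundaries are its \emph{blocks}.
A node lies \emph{on} the window if it is on the path from $v_0$ to $v_r$.
\end{definition}

Write $x\le_\J y$ when $x\in SyS$.
A $\J$-class is \emph{regular} if it contains an idempotent.
Let $\dep(x)\ge1$ be the greatest length of a chain of regular $\J$-classes that are all $\ge_\J x$, and let $H(S)$ be the greatest depth.
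Equivalently, $H(S)$ is the greatest length of a sequence of distinct idempotents with $e_ie_j=e_{\max(i,j)}$~\cite{Jecker}.
A product is at least as deep as its factors.
We need the following standard facts about idempotents $e,f$ of a finite monoid.
\begin{itemize}
\item[(G1)] If $e\le_\J f$ and $\dep(e)\le\dep(f)$, then $e\mathrel\J f$. If moreover $e\in fSf$, then $e=f$.
\item[(G2)] If $xf\mathrel\J f$, then $f\in Sxf$.
\end{itemize}

\begin{theorem}[{\cite[Theorems 1 and 2]{Jecker}}]\label{thm:jecker}
Any $R(S,r)=(r|S|^4)^{H(S)}+1$ nodes on a path include the boundaries of an $r$-window.
The monoid of $d\times d$ Boolean matrices has $H=(d^2+d+2)/2$.
\end{theorem}

\subsection{HOPDA}

We use the model of~\cite{HKO}.
An order-$0$ stack is a character, and an order-$j$ stack is a sequence of order-$(j-1)$ stacks.
We write $s:s'$ for $s'$ with $s$ added on top.
The operations $\push_j$ and $\pop_j$ duplicate and remove the topmost order-$(j-1)$ stack, and $\rew_\gamma$ replaces the top character by $\gamma$.
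An $n$-PDA has an order-$n$ stack and rules $(p,\gamma)\xrightarrow{b}(p',o)$.
Such a rule applies in control state $p$ with top character $\gamma$.
It outputs $b\in\Sigma\cup\{\varepsilon\}$, performs $o$ and moves to $p'$.
The initial stack holds one character.
At polynomial cost, we assume acceptance in a unique final state with an empty order-$n$ stack.

\subsection{Terms}

Fix $q\ge2$.
The signature $\Delta_0$ has constants $\emptyset$, $\varepsilon$ and $a\in\Sigma$, a unary symbol $\bullet$, and binary symbols $+$ and $\cdot$.
The signature $\Delta_k$ extends $\Delta_{k-1}$ by constants $z^k_1,\dots,z^k_q$ and a symbol $\sub_k$ with children numbered $0,\dots,q$.
A \emph{$k$-term} is a finite term over $\Delta_k$.

We interpret $k$-terms in an algebra $V_k$.
The algebra $V_0$ consists of all languages, with $\bullet$ the identity, $+$ union and $\cdot$ concatenation.
The algebra $V_k$ consists of the continuous maps $V_{k-1}^q\to V_{k-1}$.
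Here $z^k_i$ is the $i$th projection, $\sub_k(f_0,\dots,f_q)(x)=f_0(f_1(x),\dots,f_q(x))$, and the symbols of $\Delta_{k-1}$ act pointwise.
The language of $t$ is $\lang(t)=\sem t(\bot)\cdots(\bot)$.

For $k$-terms we write $s\preceq s'$ when $\dc\lang(C[s])\subseteq\dc\lang(C[s'])$ for all contexts $C$ over $\Delta_k$.
This preorder is compatible with all symbols, and it holds whenever $\sem s\le\sem{s'}$.

A \emph{$k$-grammar} $G$ is a regular tree grammar with productions $X\to\sigma(X_1,\dots,X_l)$, $\sigma\in\Delta_k$, that include $X\to X+X$ for every $X$.
Let $T_X$ be the set of terms generated from $X$.
The language $\lang(G)$ is the union of $\lang(t)$ over the terms generated from the start symbols.
A $0$-grammar is thus a context-free grammar.

\begin{lemma}[HOPDA to Grammars]\label{lem:translate}
From an $n$-PDA we can compute in polynomial time an $(n-1)$-grammar with the same language.
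\end{lemma}
\begin{proof}
Identify $1,\dots,q$ with the pairs of control states.
Take nonterminals $F_{\gamma,p,p''}$, and let $F_\gamma$ be the tuple of those with first index $\gamma$.
Each has the productions $F\to\emptyset$ and $F\to F+F$.
For each rule $(p,\gamma)\xrightarrow b(p',o)$ add $F_{\gamma,p,p''}\to b\cdot t$, where
\[
t=\begin{cases}
F_{\gamma',p',p''}&o=\rew_{\gamma'},\\
z^{n-j}_{p',p''}&o=\pop_j,\ j<n,\\
\sub_{n-j}(F_{\gamma,p',p''},F_\gamma)&o=\push_j,\ j<n,\\
\varepsilon&o=\pop_n,\ p''=p',\\
F_{\gamma,p',p_1}\cdot F_{\gamma,p_1,p''}&o=\push_n,\text{ for any }p_1.
\end{cases}
\]
Right-hand sides are split using auxiliary nonterminals.
By continuity, the least solution $\sem\gamma\in V_{n-1}^q$ for $F_\gamma$ is the supremum of the generated terms.
Give an order-$j$ stack, $j<n$, a meaning in $V^q_{n-1-j}$ by $\sem{s:s'}=\sem s(\sem{s'})$, with $\bot$ for empty stacks.

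For $s$ of order $n-1$, let $\mathrm{Run}(s)_{p,p'}$ be the set of outputs of runs that start in $p$ with $s$ on top and end by removing it in $p'$.
The productions mirror the first step of a run, so $\mathrm{Run}(s)\le\sem s$ by induction on runs.
Conversely, write $f\lhd s$ if $s$ has order $n-1$ and $f\le\mathrm{Run}(s)$, or if $s$ has lower order and $f(f')\lhd s:s'$ whenever $f'\lhd s'$.
Then $\bot\lhd s$ always holds, and the productions preserve $F_\gamma\lhd\gamma$.
Hence $\sem\gamma\lhd\gamma$, and $\sem s=\mathrm{Run}(s)$.
The start symbol is given by the initial character and the initial and final states.
\end{proof}

\subsubsection*{Evaluation}

Let $t$ be a $k$-term, $k\ge1$, and $z=(z_1,\dots,z_q)$ a tuple of $(k-1)$-terms.
We define the $(k-1)$-term $t\ev z$ that results from carrying out the substitutions $\sub_k$.
Each node $v$ of $t$ has a \emph{position} $(v,0)$ that \emph{enters} $v$, and positions $(v,i)$, $1\le i\le q$, that \emph{leave} $v$.
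If $v$ is labelled $\sigma\in\Delta_{k-1}$, then $(v,0)$ is labelled $\sigma$ and its successors enter the children of $v$.
Every other position is labelled $\bullet$ and has one successor.
\begin{itemize}
\item The successor of $(v,0)$ enters child $0$ if $v$ is labelled $\sub_k$, and is $(v,i)$ if $v$ is labelled $z^k_i$.
\item Let $i\ge1$ and let $u$ be the parent of $v$. The successor of $(v,i)$ enters child $i$ of $u$ if $u$ is labelled $\sub_k$ and $v$ is its child $0$. Otherwise it is $(u,i)$.
\item If $v$ is the root and $i\ge1$, then $(v,i)$ is followed by $z_i$.
\end{itemize}
Each position unfolds to a $(k-1)$-term, and $t\ev z$ is the term at the position entering the root.
By induction $\sem{t\ev z}=\sem t(\sem z)$, so $\lang(t)=\lang(t\ev{\emptyset,\dots,\emptyset})$.
A \emph{run} of $t$ is a path of positions.
It enters each node at most once, and then stays in the subtree of that node until it leaves it.

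\section{The Upper Bound}\label{sec:upper}

\subsection{Outline of Proof}

We turn a $k$-grammar into a $(k-1)$-grammar whose nonterminals are positions.
To leave a node, a run must know the path from the root to that node, so this path acts as a stack.
We keep the stack short by allowing a letter $\Omega_f$ that stands for all cycles with a given idempotent value $f$.

The difficulty is that inserting a cycle into a term can lose words.
A substitution such as $(z_1,z_2)\mapsto(z_1\cdot z_2,\,a)$ discards $z_2$ as a separate argument.
We therefore follow each inserted cycle by a second copy of the window that preceded it, which rebuilds such arguments.
These copies overlap, and they overlap in more complicated ways after each evaluation.
Section~\ref{sec:pump} shows that the overlaps do no harm.

We write $E_k$ for any bound of the form $\exp_k(q^{O(1)})$, with constants depending on $k$.

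\subsection{Sorts and Values}

By induction on $k$ we give each $k$-term a \emph{sort}.
Given an \emph{environment} for the root, we also give each node an environment and each edge a value in a finite monoid $M_k$.

For $k=0$, the sort says whether $\lang(t)$ is empty.
There is only one environment, and $M_0=\{0,1\}$ under multiplication.
An edge has value $0$ exactly when it comes from a node labelled $\cdot$ whose other child has the empty language.

For $k\ge1$, an environment is a $q$-tuple of sorts of $(k-1)$-terms.
Take arguments $z$ whose sorts form the environment of the root.
Each position then has a sort, namely that of its term.
The \emph{annotation} of $v$ is the tuple of sorts of $(v,0),\dots,(v,q)$.
Its first component is the \emph{output sort} of $v$, and the others form the environment of $v$.
A run, together with an order-$(k-1)$ environment for its first position, has a value in $M_{k-1}$.
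For positions $c,c'$, let $\mathrm{Val}(c,c')$ be the set of values of runs from $c$ to $c'$, over all such environments.
\begin{itemize}
\item The \emph{profile} of $v$ consists of its output sort and the sets $\mathrm{Val}((v,0),(v,i))$ for $i\ge1$.
The sort of $t$ maps each environment to the resulting profile of the root.
\item For $u<v$, the value $\mu(u,v)$ consists of the annotations of $u$ and $v$, the set $U_0=\mathrm{Val}((u,0),(v,0))$, and the sets $U_{ij}=\mathrm{Val}((v,i),(u,j))$ for $i,j\ge1$.
\end{itemize}
The product of two values is defined when the middle annotations agree.
Its sets are $U_0U'_0$ and $\bigcup_lU'_{il}U_{lj}$, where undefined products are omitted.
This agrees with concatenation of paths, because the runs in question pass through exactly one position of the middle node.
We obtain $M_k$ by adjoining an identity, and a zero for undefined products.

\begin{lemma}[Sorts and Values]\label{lem:sorts}
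\leavevmode
\begin{enumerate}
\item The label of a node and the sorts of its children determine its sort. With its environment, they determine the environments of the children and the values of the edges to them.
For $k\ge1$ and a fixed environment, the same holds with profiles in place of sorts.
\item If a node is labelled $\bullet$ or $+$ and its children have the same sort, then so does the node, and its edges do not change the value of an adjacent path.
The same holds for profiles.
If the children only share an output sort, the node has that output sort and the union of their sets of values.
\item For $k\ge1$, the numbers of environments, profiles and values are at most $E_k$, the operations above are computable in time $E_k$, and $H(M_k)\le E_{k-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $k$, and the case $k=0$ is immediate.
A run through a node consists of runs through children joined by single moves.
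The values of these moves are given by the first item at order $k-1$, which also shows that only the sorts of $z$ matter.
This proves the first item.
In the second item the joining moves are labelled $\bullet$ or $+$, and by induction they do not change values.

There are at most $E_k$ sorts of order $k-1$ and at most $E_k$ subsets of $M_{k-1}$.
This gives the stated sizes, and at most $E_{k+1}$ sorts of order $k$.
In a chain of idempotents, all but the adjoined ones have the same annotation.
For a fixed annotation, let each set act on $M_{k-1}$ by right multiplication.
This represents $U_0$, and after transposition $(U_{ij})$, faithfully by Boolean matrices of total dimension $(q+1)|M_{k-1}|$.
Theorem~\ref{thm:jecker} now bounds $H(M_k)$.
\end{proof}

We fix the lengths of the windows to be used.
Let $r_0=2$ and, for $k\ge1$,
\[
h_k=q\,R(M_{k-1},r_{k-1}),\qquad w_k=2h_k+1,\qquad
r_k=\bigl(2(H(M_k)+2)\,R(M_k,w_k)\bigr)^{H(M_k)}+1 .
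\]
All three are at most $E_k$.

\subsection{Reduction to Lower Orders}

Let $G$ be a $k$-grammar with $k\ge1$.
Using Lemma~\ref{lem:sorts}, refine each nonterminal by an environment and a profile.
Start symbols get the environment of $(\emptyset,\dots,\emptyset)$.
Then remove useless nonterminals.
The result generates the same terms and is larger by a factor $E_k$.
It is still a $k$-grammar, by the second item of the lemma.
From now on $G$ is this refined grammar.

An \emph{edge} of $G$ is a production $p\to\sigma(p_1,\dots,p_l)$ with a chosen $i$.
It leads from $p$ to $p_i$ and has a value in $M_k$.
Let $S$ be the monoid whose elements also record the nonterminals at both ends.
As above, $H=H(S)\le E_{k-1}$.
Put
\[
R=R(S,w_k),\qquad A=(R|S|+1)(H+3)R,\qquad B=(A+1)^H .
\]
A \emph{choice} is a family $\tau$ of terms $\tau_p\in T_p$.
It turns each path of $G$ into a context, by supplying the subterms off the path.
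Fix a choice $\tau^0$ of terms of minimal height.
For each idempotent $f\in S$ that is the value of a nonempty path, take a shortest such path, and let $Q_f$ be its $w_k$th power.

\begin{definition}[$G_{-1}$]
A \emph{stack} is a path from a start symbol, of length at most $B$, made of edges and letters $\Omega_f$.
The letter $\Omega_f$ counts as a cycle of value $f$.
For a stack $\theta$ we have the following rules, whenever all words occurring in them are stacks.
\begin{itemize}
\item \emph{Step:} $\theta\to\sigma(\theta\delta_1,\dots,\theta\delta_l)$, for each production of the nonterminal at the end of $\theta$, with symbol $\sigma$ and edges $\delta_1,\dots,\delta_l$.
\item \emph{Push:} $\theta\to Q_f[\theta\Omega_f]$.
\item \emph{Fold:} $\theta\to Q_f[\theta^-\Omega_f]$, if $\theta=\theta^-\Omega_fC$ and $f\mu(C)=f$.
\end{itemize}
Here $Q_f$ is made into a context by $\tau^0$.
Give each rule its own copy of its right-hand side.
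Identify the root with $\theta$ and the holes with the stacks that fill them.
The nonterminals of $G_{-1}$ are the positions of all these nodes.
There is a production $c\to\sigma(c_1,\dots,c_l)$ whenever some rule gives the position $c$ the label $\sigma$ and the successors $c_1,\dots,c_l$.
For each empty stack $\theta$, the position $(\theta,0)$ is a start symbol, and $(\theta,i)\to\bullet\,\emptyset$ for $i\ge1$.
Finally, we add all productions $c\to c+c$.
\end{definition}

The next lemma is proved in Section~\ref{sec:correct}.

\begin{lemma}[Correctness of $G_{-1}$]\label{lem:correct}
$\dc\lang(G)=\dc\lang(G_{-1})$.
\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let the original $k$-grammar have size $g$.
Then $|S|\le(gE_k)^{O(1)}$ and $B\le(gE_k)^{E_{k-1}}$.
The path $Q_f$ has length at most $w_k|S|$, and the terms $\tau^0_p$ have height at most $gE_k$.
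So $G_{-1}$ is computed in time exponential in $(gE_k)^{E_{k-1}}$.

Put $m=n-1$ and start from the $m$-grammar of Lemma~\ref{lem:translate}.
If $1\le k\le m$ and $g$ is at most $(2m-k)$-fold exponential in $|P|$, then so is $(gE_k)^{E_{k-1}}$.
The next grammar is therefore at most $(2m-k+1)$-fold exponential.
After $m$ reductions we have a context-free grammar of $2m$-fold exponential size.
One more exponential gives the NFA, and $2m+1=2n-1$.
\end{proof}

\section{Pumping}\label{sec:pump}

\subsection{Plans}

A plan shows how to follow every branch of $t$ inside $t'$.
At the end of a window it may skip part of $t'$ and go back in $t$.

\begin{definition}[Plans]
Let $t,t'$ be $k$-terms with the same root environment, and let $r\ge2$.
An \emph{$r$-plan} from $t$ to $t'$ is a finite tree with maps $\varphi$ into $t$ and $\psi$ into $t'$ that send root to root.
Each plan node $x$ is of one of two kinds.
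\begin{itemize}
\item A \emph{step}. The nodes $\varphi x$ and $\psi x$ have the same label and the same values on their outgoing edges. The children of $x$ are mapped to the pairs of corresponding children, one to each pair.
\item A \emph{jump}. There is an $r$-window $v_0<\dots<v_r=\varphi x$ in $t$, of value $e$ say, and $x$ has a single child $y$ with
\[
\varphi y=v_1,\qquad \psi x<\psi y,\qquad e\,\mu(\psi x,\psi y)=e .
\]
We call $v_0$ the \emph{origin}, $v_1$ the \emph{target} and $y$ the \emph{landing} of the jump.
\end{itemize}
\end{definition}

For $k\ge1$, the nodes $\varphi x$ and $\psi x$ have the same annotation.
We abbreviate $\mu(\psi x,\psi y)$ to $\mu'(x,y)$.
This section proves the following.

\begin{lemma}[Pumping]\label{lem:pump}
Let $s,s'$ be $k$-terms of the same sort. If for every environment there is an $r_k$-plan from $s$ to $s'$, then $s\preceq s'$.
\end{lemma}

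The proof alternates two operations.
\emph{Tidying} turns an arbitrary plan into one with properly nested windows.
\emph{Lifting} turns such a plan into an arbitrary plan between the evaluated terms.

\subsection{Tidy Plans}

For $a\le\varphi x$, let $x[a]$ be the last node mapped to $a$ on the plan path from the root to $x$.
These nodes form the \emph{trail} of $x$.
Passing to the child of a step extends the trail.
Passing to a landing removes the trail from the target downwards and appends the landing.
A jump is \emph{open} at $x$ if its landing is on the trail of $x$.

\begin{definition}[Tidy Plans]
A plan is \emph{tidy} if the following holds whenever a jump $j$ is open at a jump $j'$.
\begin{itemize}
\item[(T)] If some boundary of $j'$ lies on the window of $j$, then the window of $j'$ lies strictly inside a block of $j$.
\end{itemize}
\end{definition}

The target of $j$ is a boundary of $j$, so (T) has this consequence.
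\begin{itemize}
\item[(T$'$)] If the target of $j$ lies on the window of $j'$, then no boundary of $j'$ lies on the window of $j$.
\end{itemize}

\begin{lemma}[Values along Plans]\label{lem:values}
\leavevmode
\begin{enumerate}
\item In any plan, let $o\le\varphi x$. If all jumps taken on the path from $x$ to $y$ have origin $\ge o$, then $\mu(o,\varphi x)\,\mu'(x,y)=\mu(o,\varphi y)$.
\item In a tidy plan, let $o\le a\le\varphi x$. If all jumps open at $x$ with target $>a$ have origin $\ge o$, then $\mu(o,a)\,\mu'(x[a],x)=\mu(o,\varphi x)$.
\item In a tidy plan, let $j$ have window $v_0<\dots<v_r$ of value $e$. If $j$ is open at $y$ and $\varphi y$ is a boundary of $j$, then $\mu'(j[v_i],y)=e$ for $1\le i<r$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first equation is preserved by steps.
It is preserved by jumps because $\mu(o,v_r)=\mu(o,v_0)e=\mu(o,v_1)$.

For the second, all jumps between $x[a]$ and $x$ have target $>a$.
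If such a jump $j$ is not open at $x$, its landing was removed by a later jump $j'$, and its target lies on the window of $j'$.
By (T$'$), the origin of $j$ is below the target of $j'$, and hence below $a$.
So the first item applies.

For the third, (T$'$) shows that jumps open at $j$ with target $>v_i$ have origin $>v_i$.
Hence $\mu'(j[v_i],j)=e$, and this absorbs the value of the jump itself.
By (T), jumps open at $y$ with target $>v_1$ have origin $>v_1$.
So the value from the landing to $y$ is $\mu(v_1,\varphi y)\in\{1,e\}$.
\end{proof}

\subsection{Segments}

We give a way of choosing windows that keeps a plan tidy and leaves many windows available.
Let the edges of $t$ have values in a monoid $S$, and put $H=H(S)$ and $R=R(S,w_k)$.

We assign \emph{levels} from the top down.
The root has level $H+1$.
The level of any other node $v$ is the largest $d\le H$ with $\dep(\mu(u_d,v))\ge d$, where $u_d$ is the nearest proper ancestor of level at least $d$.
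Two nodes $u<v$ of level $d$ are in the same \emph{class} if no node between them has a greater level.
In that case
\begin{equation}\label{eq:depth}
\dep(\mu(u,v))=d ,
\end{equation}
since the path from $u$ to $v$ contains the path from $u_d$ and is contained in the path from $u_{d+1}$.

Along each path, cut every class into \emph{segments} of $R$ consecutive nodes, starting from the top.
Segments on different paths are regarded as the same if they have the same first node.
A $w_k$-window ending at $\varphi x$ is \emph{permitted} at $x$ if
\begin{itemize}
\item its boundaries lie in one segment,
\item no jump open at $x$ has its boundaries in this segment, and
\item using it for a jump at $x$ would respect (T).
\end{itemize}
A plan that uses only permitted windows is tidy.
The level of such a jump is the level of its boundaries.

\begin{lemma}[Segments]\label{lem:segments}
Suppose all jumps before $x$ use permitted windows, and take $H+1$ complete segments of one class on the path to $\varphi x$.
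One of them contains the target of a jump open at $x$, or the boundaries of a window that ends at a node $a$ and is permitted at $x[a]$.
\end{lemma}
\begin{proof}
Suppose none contains such a target.
By Theorem~\ref{thm:jecker} each contains a window, and this window can only fail to be permitted by violating (T) for some open jump $j$.
Then a node of the segment lies on the window of $j$, although $j$ belongs to another segment.
So $j$ has greater level than the class.
Its target is therefore above the first node $c$ of the class, and $c$ lies on its window.

If the whole segment lay on the window of $j$, it would lie strictly inside a block.
So $j$ spoils only the segment in which the path to $\varphi x$ departs from its window.
Finally, there is at most one such $j$ of each level.
Given two, the later target would lie on the earlier window, so they would share a segment.
Hence at most $H$ segments are spoiled.
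\end{proof}

\begin{lemma}[Tidying]\label{lem:tidy}
Let $k\ge1$. If there is an $r_k$-plan from $t$ to $t'$, there is a tidy $w_k$-plan from $t$ to $t'$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the given plan and take $S=M_k$.
We build $\Pi'$ from the root down, out of nodes of $\Pi$.
At $x$, we look for a permitted window, with value $f$ and second boundary $v_1$ say, and for a proper descendant $y$ of $x$ in $\Pi$ such that
\[
\varphi y=v_1\quad\text{and}\quad f\mu'(x,y)=f .
\]
If they exist, we jump to such a $y$ that has no other such node below it.
Otherwise we step as $\Pi$ does.
This terminates because we always descend in $\Pi$.
It remains to show that, when no jump is found, $x$ is a step of $\Pi$.
Trails and open jumps below refer to $\Pi'$.

Suppose $x$ is a jump of $\Pi$.
Continue from $x$ in $\Pi$, always moving towards $\varphi x$, until a step mapped to $\varphi x$ is reached.
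Among the jumps on this \emph{continuation}, take one whose origin is nearest the root.
Let $b_0<\dots<b_{r_k}$ be its window and $e$ its value.
After this jump the continuation visits every $v$ with $b_1\le v\le\varphi x$.
By Lemma~\ref{lem:values}(1), each such $v$ is $\varphi y_v$ for a proper descendant $y_v$ of $x$ with
\begin{equation}\label{eq:cont}
\mu(o,\varphi x)\,\mu'(x,y_v)=\mu(o,v)\qquad\text{for all }o\le b_0 .
\end{equation}

\emph{Case 1: some jump open at $x$ has target $\ge b_1$ and origin $<b_0$.}
Take such a jump whose origin $o$ is nearest the root.
Let $v$ be its target and $f=\mu(o,v)$ its value.
Lemma~\ref{lem:values}(2) and \eqref{eq:cont} give $f\mu'(x[v],y_v)=f$.
So this jump could have landed at $y_v$, below its actual landing $x[v]$.
This contradicts the construction.

\emph{Case 2: there is no such jump.}
Put $N=(H+2)R$.
We first find a class with nodes in $N$ different blocks between $b_1$ and $b_{r_k}$, counting each boundary with the block above it.
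Suppose $(2N)^d$ consecutive blocks contain no level above $d$, as is the case for $d=H$.
Either $N$ of them contain a node of level $d$, and we are done, or $(2N)^{d-1}$ consecutive ones contain no level above $d-1$.
The latter is impossible for $d=1$.

Let $d$ be the level of the class found.
A whole block lies between two of its nodes, so $\dep(e)\le d$ by \eqref{eq:depth}.
The class has $H+1$ complete segments between $b_1$ and $b_{r_k}$.
Lemma~\ref{lem:segments} provides in one of them an open jump or a permitted window.
Let $v_0,v_1$ be its first two boundaries and $f$ its value.
Let $a=v_1$ for an open jump, and let $a$ be the last boundary for a permitted window.
In both cases $\mu(b_0,a)=\mu(b_0,v_1)$.
Put $g=\mu'(x[a],y_{v_1})$.
Lemma~\ref{lem:values}(2) and \eqref{eq:cont} give
\[
\mu(b_0,v_1)\,g=\mu(b_0,v_1) .
\]
Now $e\le_\J\mu(b_0,v_1)=\mu(b_0,v_0)f\le_\J f$, and $\dep(f)=d$.
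By (G1) these elements are $\J$-equivalent.
By (G2), $f$ is a left multiple of $\mu(b_0,v_1)$, and so $fg=f$.

For an open jump, this again gives a landing below the actual one.
For a permitted window, it shows that a jump was available at $x[a]$.
But $x[a]$ is either $x$ or a step of $\Pi'$, so none was.
\end{proof}

\subsection{Lifting}

\begin{lemma}[Lifting]\label{lem:lift}
Let $k\ge1$, and suppose there is a tidy $w_k$-plan from $t$ to $t'$ for the environment given by the sorts of $z$.
Then $t\ev z$ and $t'\ev z$ have the same sort, and for every environment there is an $r_{k-1}$-plan from $t\ev z$ to $t'\ev z$.
\end{lemma}
\begin{proof}
The sorts agree because the roots have the same annotation.
Fix an environment for $t\ev z$ and put $h=h_k$.
Runs start by entering the root of $t$, and we identify them with nodes of $t\ev z$.
We say that $\rho$ \emph{enters} or \emph{leaves} a node if its last position does.
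If $\rho$ has entered $a$, then $\rho_a$ is its prefix that enters $a$.

Let $\rho$ end in $(\varphi x,i)$, $0\le i\le q$.
Call $(\rho,x)$ \emph{good} if there is a finite tree of steps and jumps, as in an $r_{k-1}$-plan, that starts from the node $\rho$ and the term at $(\psi x,i)$, the latter with the environment of $\rho$.
We must show that the initial pair is good.

\medskip\noindent\emph{Three rules.}
The first rule is to follow a step.
If $x$ is a step and $\rho$ enters $\varphi x$, or $x$ is the child of a step and $\rho$ leaves $\varphi x$, then the two positions have corresponding successors of equal sorts.
So $(\rho,x)$ is good if the resulting pairs are.
A pair that leaves the root is good, since both sides continue with the same $z_i$.

For the other two rules, let $j$ be a jump with boundaries $v_0,\dots,v_{2h+1}$ and value $e$.
\begin{itemize}
\item We say $\rho$ \emph{calls} $j$ at $x$ if $x$ is on the trail of $j$, $\rho$ enters $\varphi x$, and $\rho$ ends an $r_{k-1}$-window of $t\ev z$ whose boundaries enter nodes among $v_{h+1},\dots,v_{2h}$.
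Let $\rho_b$ be the second boundary of this window.
If $j$ is open at $y$, $\varphi y=b$ and $(\rho_b,y)$ is good, then $(\rho,x)$ is good.
\item We say $\rho$ \emph{returns from} $j$ if it ends an $r_{k-1}$-window whose boundaries leave nodes among $v_1,\dots,v_h$, all with the same index $i$.
Let $\rho'$ be the second boundary, leaving $b$.
If $j$ is open at $x$, $\rho$ leaves $\varphi x$ and $(\rho',j[b])$ is good, then $(\rho,x)$ is good.
\end{itemize}
To justify these, let $e'$ be the value of the window in $t\ev z$.
It belongs to the set $U_0$, respectively $U_{ii}$, of $e$.
By Lemma~\ref{lem:values}(3), the path of $t'$ between the two plan nodes has value $e$.
So $t'$ has a run of value $e'$ between the required positions, and this is a legal jump.

By the choice of $h$, a run that enters $v_{2h+1}$ has a proper prefix that calls $j$.
Likewise, a run that has left $v_h,\dots,v_1$ has a prefix that returns from $j$.

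\medskip\noindent\emph{The invariant.}
Let $\rho$ enter $\varphi x$.
We say $x$ is \emph{covered} for $\rho$ if $(\rho',x)$ is good for every extension $\rho'$ that leaves $\varphi x$.
We say $x$ is \emph{ready} for $\rho$ if it is covered and either is the root, or there is an $a<\varphi x$ such that
\begin{itemize}
\item $x[a]$ is ready for $\rho_a$, and $\rho_a$ calls no jump at $x[a]$, and
\item no jump with $x$ on its trail has a boundary strictly between $a$ and $\varphi x$.
\end{itemize}
Unwinding this definition gives:
\begin{itemize}
\item[($*$)] Let $x$ be ready for $\rho$ and on the trail of $j$, and let $v<\varphi x$ be a boundary of $j$. Then $j[v]$ is ready for $\rho_v$, and $\rho_v$ calls no jump there.
\end{itemize}
The root is ready.
We prove that $(\rho,x)$ is good whenever $x$ is ready for $\rho$, by induction on the size of the plan below $x$.

\medskip\noindent\emph{Case 1: $\rho$ calls no jump at $x$.}
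Then $x$ is a step, since otherwise a proper prefix of $\rho$ would call it, contrary to ($*$).
A child of $x$ is ready for an extension of $\rho$ as soon as it is covered, with $a=\varphi x$.
Consider first a child that is not child $0$ of $\sub_k$.
Leaving it is followed by leaving $\varphi x$, so it is covered.
By induction, entering it gives a good pair.
Leaving child $0$ of $\sub_k$ is followed by entering another child, so it is covered too.
Thus all successors of $(\rho,x)$ are good, where for the label $z^k_i$ we use that $x$ is covered.

\medskip\noindent\emph{Case 2: $\rho$ calls $j$ at $x$.}
Let $b$ be as in the call rule and let $v_0$ be the origin of $j$.
From the landing of $j$, follow the plan towards $b$ until the first node $y$ with $\varphi y=b$.
Call this plan path the \emph{track}.
By (T), each jump taken on it has its window strictly inside a block of $j$ above $b$, and $j$ stays open.
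Call these jumps, together with $j$, \emph{inner}.
A \emph{side node} is a child, not on the track, of a track node other than $y$.

\emph{Claim A. Let $y'$ be $y$ or a side node. If $y'$ is covered for $\rho_b$ or an extension of it, then it is ready for that run.}

Take $a=v_0$.
The first condition holds by ($*$), as $y'[v_0]=j[v_0]$.
Suppose a jump with $y'$ on its trail has a boundary strictly between $v_0$ and $\varphi y'$.
This boundary is on the window of $j$, which is open at that jump.
By (T), its window lies strictly inside a block of $j$.
But its window contains $\varphi y'$, which is a boundary of $j$ or is off the window of $j$.
This proves the claim.

\emph{Claim B. Let $y'$ be on the track and let $\rho'$ extend $\rho_b$ and leave $\varphi y'$. If no proper prefix of $\rho'$ returns from an inner jump open at $y'$, then $(\rho',y')$ is good.}

We use induction along the track.
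Suppose first that $\rho'$ returns from an inner jump $j'$ open at $y'$.
Let $\rho''$, leaving $c$, be the second boundary of the window.
We need $(\rho'',j'[c])$ to be good.
If $j'=j$, this holds because $j[c]$ is covered, by ($*$).
Otherwise $j'[c]$ is earlier on the track, and we check the hypothesis of the claim for it.
Let $j''$ be an inner jump open at $j'[c]$.
If its target is above that of $j'$, it is open at $y'$ and the hypothesis is inherited.
If not, (T$'$) shows that $c$ is not on its window.
That window then lies wholly above $c$, so $\rho''$ has left none of its boundaries.

Now suppose $\rho'$ returns from no such jump.
Then $y'$ is not a landing, for otherwise $\rho'$ would have left the boundaries numbered $h,\dots,1$ of that jump.
So $y'$ is the child of a step $y''$ on the track.
If the next position leaves $\varphi y''$, we apply the claim to $y''$.
Otherwise it enters a side node.
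A run inside the subtree of this side node leaves no boundary of an inner jump, and on leaving the side node it goes on to leave $\varphi y''$.
So the side node is covered, by the claim for $y''$.
It is ready by Claim A, and the main induction gives a good pair.
This proves Claim B.

The hypothesis of Claim B always holds for $y'=y$, because the boundaries concerned are all strictly above $b$.
So $y$ is covered for $\rho_b$, and hence ready.
By the main induction $(\rho_b,y)$ is good, and the call rule shows that $(\rho,x)$ is good.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Lemma~\ref{lem:pump}]
Since $s$ and $s'$ have the same sort, adding steps gives an $r_k$-plan from $t=C[s]$ to $t'=C[s']$ for any context $C$.
We show $\dc\lang(t)\subseteq\dc\lang(t')$ by induction on $k$.

Let $k=0$, and write $\lang(v)$ for the language of the subterm at $v$.
A path of value $1$ from $u$ to $v$ gives $\lang(v)\subseteq\dc\lang(u)$.
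We show from the leaves of the plan upwards that $\lang(\varphi x)\subseteq\dc\lang(\psi x)$ whenever the path from the root to $\varphi x$ has value $1$.
At a step, either all outgoing edges have value $1$ and we use the children, or $\lang(\varphi x)$ is empty.
At a jump with landing $y$ the window has value $1$, so $\mu'(x,y)=1$ and
\[
\lang(\varphi x)\subseteq\dc\lang(\varphi y)\subseteq\dc\lang(\psi y)\subseteq\dc\lang(\psi x) .
\]

For $k\ge1$, apply Lemmas~\ref{lem:tidy} and~\ref{lem:lift} with $z=(\emptyset,\dots,\emptyset)$.
The induction hypothesis gives $t\ev z\preceq t'\ev z$, and these terms have the languages of $t$ and $t'$.
\end{proof}

Lemmas~\ref{lem:lift} and~\ref{lem:pump} together give the form we use below.

\begin{corollary}\label{cor:tidy}
If there is a tidy $w_k$-plan from $t$ to $t'$ for the environment given by $z$, then $t\ev z\preceq t'\ev z$.
\end{corollary}

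\section{Correctness of Reduction}\label{sec:correct}

We now prove Lemma~\ref{lem:correct}, with $S$, $H$, $R$, $A$ and $B$ as in the definition of $G_{-1}$.

\subsection{From Terms to Stacks}

\begin{lemma}[$G$ to $G_{-1}$]
$\lang(G)\subseteq\dc\lang(G_{-1})$.
\end{lemma}
\begin{proof}
Fix a derivation of a term $t$ in $G$, so that the edges of $t$ have values in $S$.
We build a term $t'$ and a plan from $t$ to $t'$ together.
If some window is permitted at the current plan node, with value $f$ say, we insert the context $Q_f$ into $t'$ and jump.
Otherwise we copy the current production and step.

This terminates.
Mark the landings on the trail by $1$ and the other nodes by $0$.
A step appends a $0$, while a jump changes a $0$ to $1$ and deletes what follows.
The resulting word has bounded length and increases lexicographically.

The term $t'$ is generated by $G$, so corresponding edges have equal values and we have a tidy plan.
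By Corollary~\ref{cor:tidy}, $\lang(t)\subseteq\dc\lang(t')$.
It remains to label the plan nodes by stacks according to the rules of $G_{-1}$, for then $G_{-1}$ generates $t'\ev{\emptyset,\dots,\emptyset}$.

A \emph{$d$-phase} is a maximal part of a plan path that visits only levels $\le d$.
At a step we use the step rule.
At a jump of level $d$ and value $f$, we fold back to a letter $\Omega_f$ pushed by a level-$d$ jump of the current $d$-phase, if the fold rule allows it.
Otherwise we push.
We show that the level-$d$ nodes of a $d$-phase never have more than $A$ letters on the stack.

Within the phase, a level-$d$ jump stays open, and later level-$d$ jumps belong to later segments of the same class.
Suppose these jumps have $R$ copies of the same letter on the stack, as in $\Omega_fC_1\Omega_fC_2\cdots\Omega_f$.
Put $c_i=f\mu(C_i)$.
Folding preserves values.
So, by Lemma~\ref{lem:values}(1), $c_i\cdots c_{i'}$ is the value of the path in $t$ from the origin of one of these jumps to the last boundary of a later one.
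It therefore lies in $fSf$ and, like $f$, has depth $d$ by \eqref{eq:depth}.
By Theorem~\ref{thm:jecker} some such product is idempotent, and by (G1) it equals $f$.
But then the later jump would have folded.

Hence the level-$d$ jumps of the phase have at most $R|S|$ letters on the stack.
These divide the letters of the phase into at most $R|S|+1$ parts, each produced by a stretch without level-$d$ jumps.
Such a stretch has fewer than $(H+3)R$ steps of level $d$.
Otherwise it would pass $H+1$ complete segments containing no target, and Lemma~\ref{lem:segments} would have forced a jump.
This gives the bound $A$.

Let $B_d$ bound the number of letters that a $d$-phase has on the stack.
We can take $B_0=0$ and $B_d+1=(A+1)(B_{d-1}+1)$.
Counting one letter for the root, all stacks have length at most $B_H+1=B$.
\end{proof}

\subsection{The Other Direction}

Let $I$ be a path of $G$ from a start symbol to $p$, and let $\tau$ be a choice.
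Fill the hole of the resulting context with $\tau_p$, and take the arguments $(\emptyset,\dots,\emptyset)$ at the root.
We write $\args(I,\tau)$ for the tuple of terms at the positions that leave the hole.
Tuples are compared componentwise.

\begin{lemma}[Pumping Arguments]\label{lem:args}
If $f\mu(C)f=f$, then $\args(I_1Q_fI_2,\tau)\preceq\args(I_1Q_fCQ_fI_2,\tau)$.
\end{lemma}
\begin{proof}
Both terms are generated by $G$, so corresponding positions have equal sorts.
Regard $Q_f$ as a $w_k$-window.
Follow a run from the hole by steps, matching $Q_f$ with its second copy.
By the time it leaves the boundary $v_1$, the run has completed a window as in the return rule of Lemma~\ref{lem:lift}.
The path from an inner boundary of the first copy to one of the second has value $f\mu(C)f=f$.
So we can jump to the first copy, exactly as in that rule.
From there on the two sides agree.
This is an $r_{k-1}$-plan for any environment, and Lemma~\ref{lem:pump} applies.
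\end{proof}

\begin{lemma}[$G_{-1}$ to $G$]
$\lang(G_{-1})\subseteq\dc\lang(G)$.
\end{lemma}
\begin{proof}
An \emph{instance} of a stack is obtained by replacing each letter $\Omega_f$ by a path $Q_fCQ_f$ of value $f$.
For a stack $\theta$ ending in $p$, and with $I$ ranging over its instances and $\tau$ over all choices, let
\[
D(\theta,0)=\{\tau_p\ev{\args(I,\tau)}\},\qquad D(\theta,i)=\{\args(I,\tau)_i\}\quad(i\ge1).
\]
We show that every term generated from $(\theta,i)$ is $\preceq$ some member of $D(\theta,i)$.
For the start symbols this is the lemma.

Any finitely many pairs $(I,\tau)$ can be replaced by a single pair that increases all these terms.
Two choices are bounded by their sum, which is a choice because of the productions $p\to p+p$.
By Lemma~\ref{lem:args}, two replacements $Q_fCQ_f$ and $Q_fC'Q_f$ are bounded by $Q_fCQ_fC'Q_f$.
In particular we may assume $\sem{\tau^0_p}\le\sem{\tau_p}$ for all $p$.
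Also, $t\ev{\args(I,\tau)}$ is below a member of $D(\theta,0)$ for every $t\in T_p$.

The sets $D$ are thus directed, which takes care of the productions $c\to c+c$.
The nonterminals inside a rule are non-recursive abbreviations.
It is therefore enough to check each rule as a whole, with members of the sets $D$ substituted for the positions of stacks.
For a step rule, we choose a common pair $(I,\tau)$, and the claim is the definition of evaluation.

Consider a rule $\theta\to Q[\theta']$, where $Q=Q_f$ and $\theta'=\theta^-\Omega_f$.
For a push, $\theta^-=\theta$.
The term obtained for $(\theta',i)$, $i\ge1$, is below $\args(IQ,\tau)_i$ for an instance $I$ of $\theta$.
For a fold, $IQ$ is an instance of $\theta'$.
For a push, we pass to the instance $IQQ$ by Lemma~\ref{lem:args}.

The term obtained for $(\theta,0)$ is below $Q[s]\ev z$, where contexts are now formed with $\tau$ and
\[
z=\args(I,\tau),\qquad s=\tau_p\ev{\args(I',\tau)}
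\]
for instances $I$ of $\theta$ and $I'$ of $\theta'$.
We may assume $I=I^-J$ and $I'=I^-J'$ for a common instance $I^-$ of $\theta^-$.
Here $J'=QCQ$, and $J$ is empty or is a path of value $f$ that begins with $Q$.
Lemma~\ref{lem:args} gives $s\preceq\tau_p\ev{\args(IJ',\tau)}$.

View $s$ as a $k$-term.
It has the output sort of $p$, and no run leaves it.
By Lemma~\ref{lem:sorts}, $s+\tau_p$ has the profile of $p$.
So there is a tidy plan from $Q[s+\tau_p]$ to $QCQ[s+\tau_p]$, with a single jump at the end of $Q$.
By Corollary~\ref{cor:tidy} and the bound on $s$,
\[
Q[s]\ev z\preceq Q[s+\tau_p]\ev z\preceq J'[s+\tau_p]\ev z\preceq J'[\tau_p]\ev z .
\]
Since $J'[\tau_p]\in T_p$, the last term is below a member of $D(\theta,0)$.
\end{proof}

\section{Lower Bounds for HOPDA}\label{sec:lower}

\begin{lemma}[Long Loops]\label{lem:loop}
Fix $n$ and let $K=\exp_{2n-1}(N)$.
In time $N^{O(1)}$ we can build an $n$-PDA subroutine that has a successful run, and whose successful runs all pass a designated state exactly $K$ times and restore the stack.
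Calls of such subroutines can be nested.
\end{lemma}
\begin{proof}
Call a visit to the designated state a \emph{tick}, and put $T=\exp_{n-1}(N)$.

We first represent numbers below $T$.
For $n=1$ they are single characters.
For $n\ge2$ we use nested counters, as do Cachat and Walukiewicz~\cite{CW}.
A $0$-number has $N$ bits.
A $(j+1)$-number is a word $b_0\ell_0b_1\ell_1\cdots$, read from the top of the stack.
Here the $b_i$ are bits, least significant first, and the \emph{addresses} $\ell_i$ are all the $j$-numbers in increasing order.
Each $j$ has its own bits and end marker.
There are $T$ different $(n-2)$-numbers.

An alternating automaton can compare two $j$-numbers $x$ and $y$, testing $y=x$ or $y=x\pm1$.
Suppose $x$ is on top and $y$ is exposed by a \emph{discard} of order $i$.
This is $\pop_i$ if $i\ge2$, and a sequence of $\pop_1$ operations up to a marker if $i=1$.
Universally choose a bit of $x$, computing on the way the bit that $y$ should have in that place.
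If $j=0$, remember the place, discard, and check.
If $j>0$, expose the address, perform $\push_{i+1}$ and discard.
Then existentially choose a place of $y$ with the required bit, and compare the two addresses for equality using a discard of order $i+1$.

This uses orders up to $i+j$, so order $n-1$ suffices for adjacent $(n-2)$-numbers.
A guessed number is validated by checking its format, validating its addresses, and checking that they count from zero to the maximum.
An $n$-PDA can run these tests on a copy of its topmost order-$(n-1)$ stack.
It uses $\push_n$ at universal choices and $\pop_n$ on success, with return states stored in the top character.

Now let $P_1$ traverse the complete binary tree of height $T$, ticking at each leaf.
It keeps the current branch on the order-$1$ stack as numbers $0,1,\dots$, each with a direction.
New numbers are guessed and tested.
It ticks $2^T$ times, and outside the tests it uses only order $1$.

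Given $P_i$, let $P_{i+1}$ save a halting configuration by $\push_{i+1}$ and then simulate $P_i$.
Instead of each tick of $P_i$, it saves the current configuration by $\push_{i+1}$.
When $P_i$ halts, it ticks, performs $\pop_{i+1}$ and resumes the saved configuration.
Each tick of $P_i$ thus doubles the rest of the computation, and $l$ ticks become $2^l$.
So $P_n$ ticks $\exp_n(T)=K$ times.
A call works above a fresh marker and restores the stack, so calls can be nested.
\end{proof}

Outputting $a$ at each tick gives the language $\{a^K\}$.
An NFA for its downward closure needs more than $K$ states.
This completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The upper bounds follow from Theorem~\ref{thm:main}, by determinisation and by the coNP bound for NFA.
The lower bounds follow the pattern of~\cite{BLS,Z16}.

Output $K$ arbitrary bits, and at one arbitrary point insert a word $bwb'$ with $|w|=K$ and $b\ne b'$.
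This gives the language $\{uv\mid |u|=|v|=K+1,\ u\ne v\}$.
A DFA for its downward closure must distinguish all $2^{K+1}$ words $u$.

For hardness, take a nondeterministic Turing machine with a $(2n-1)$-fold exponential time bound, and an input.
Choose $N$, polynomial in the input length, so that the time is below $K-3$.
Let $\lang_1$ consist of all words of length $K^2+K+6$ over the tableau alphabet, read in rows of length $K+3$.
Let $\lang_2$ consist of those that have a wrong first row, or an illegal $2\times3$ pattern, or no row beginning with the accepting state.
Both have $n$-PDA of polynomial size.
For instance, an illegal pattern is produced by inserting three letters, $K$ arbitrary letters and three more letters at some point of a loop of length $K^2$.
All words have the same length.
So $\dc\lang_1\subseteq\dc\lang_2$, and equally $\dc\lang_1=\dc\lang_2$, holds exactly when the machine rejects.
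\end{proof}

\section{Recursion Schemes}\label{sec:unsafe}

A recursion scheme has simply typed nonterminals and nondeterministic rules $F\,x_1\cdots x_l\to t$ of the ground type $o$, applied outermost first.
Letters have type $o\to o$, and a constant of type $o$ ends the word.
The order of $o$ is $0$, and that of $\tau\to\tau'$ is $\max(\mathrm{ord}(\tau)+1,\mathrm{ord}(\tau'))$.
The order of a scheme is the greatest order of a nonterminal.

\subsection{Programs with Sets}

We describe schemes as nondeterministic programs with finite control and global variables.
A variable holds a bit, a word, or a finite set of tuples of such data.
Variables can be copied, bits can be tested, and words can be extended and output.
A set can be emptied and inserted into.
We can also \emph{pick} an arbitrary member, which is not removed.
There are no equality tests.

Each program point becomes a nonterminal with all variables as parameters.
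Bits are the two projections of type $o\to o\to o$, and words have type $o\to o$.
Sets have type $(\tau_1\to\dots\to\tau_l\to o)\to o$, as do the selectors of~\cite{Uezato}.
The empty set is $\lambda c.D$, where $D$ diverges.
Inserting $\vec x$ into $s$ gives $\lambda c.\,(c\,\vec x\text{ or }s\,c)$, and picking is $s\,(\lambda\vec x.\,\mathit{Next}\cdots)$.
The choice is made before the continuation runs, so a picked value can be copied faithfully.
After $\lambda$-lifting, variables of order at most $l$ give a scheme of order at most $l+1$ and polynomial size.

A \emph{counter modulo $K$} is a procedure that reports an overflow on exactly every $K$th call.
Two such counters implement the loop
\[
\textbf{for }j=K,\dots,1\textbf{ do }\{\ \cdots\ \textbf{repeat }j\textbf{ times }\{\cdots\}\ \cdots\ \} .
\]
In round $j$ the first counter stands at $K-j$.
Call both until the second overflows, executing the inner body up to and including the overflow of the first.
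Then call the first once more, and stop if it overflows.
Both counters end at zero.

\subsection{An Audited Tape}

Given three counters modulo $K$, we implement a tape of $K$ cells.
A cell is a tuple of a \emph{tag}, which is a set of words, and some contents.
The tape is a set of cells.
\begin{itemize}
\item \emph{Initialisation.} For $j=K,\dots,1$, create a cell whose tag consists of $j$ guessed words from $\{0,1\}^K$. The third counter measures their length.
\item \emph{Sweep.} For $j=K,\dots,1$, pick a cell and form a new tag by picking $j$ times from its tag. Insert this tag, with possibly modified contents, into a new set. At the end the new set replaces the tape.
\item \emph{Audit.} Perform a sweep and output every word picked from a tag.
\end{itemize}
The \emph{certificate} is a fixed concatenation of $K(K+1)/2\le2^K$ distinct words from $\{0,1\}^K$.

\begin{lemma}[Audit]\label{lem:audit}
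If the output of the audit has the certificate as a subword, then every sweep picked in round $j$ the cell created in round $j$ of the preceding pass.
Conversely, the sweeps can all behave in this way and the audit can output the certificate.
\end{lemma}
\begin{proof}
The output has the length of the certificate, so the two are equal.
Sweeps add no words to the tags.
Hence the $K(K+1)/2$ distinct words were present before and after every sweep.
The tags are formed by $1,\dots,K$ insertions, so they always have exactly these sizes and are disjoint.
Each sweep must therefore pick each of the $K$ cells once, and must pick the cell of size $i$ in a round $j\ge i$.
This forces $j=i$.
For the converse, guess the words of the certificate and always copy them faithfully.
\end{proof}

Sweeps that visit the cells in order implement an ordinary tape.
The head and the ends are marked by bits in the contents.
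A move against the direction of the sweep is guessed one round early and then checked.

\subsection{Building the Counters}

A \emph{module of growth $F$} has an initialisation, three procedures and an audit.
It has exclusive use of three external procedures, and only its audit produces output.
For each $K\ge2$ it has a certificate.
Whenever the external procedures behave as counters modulo $K$, we require the following of any use from initialisation to audit.
\begin{itemize}
\item The three procedures can behave as counters modulo $F(K)$, with the audit outputting the certificate.
\item If the output has the certificate as a subword, then they did behave as such counters.
\end{itemize}

A \emph{chain} consists of $l$ copies of a module, each using the procedures of the previous one.
The first uses counters modulo $2$, kept in bits.
The copies are initialised from first to last and audited from last to first.
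Each audit is preceded by a fresh letter $\#$.
The certificate of the chain is assembled in the same way.

There are exactly $l$ letters $\#$ in the output.
So if the certificate of the chain is a subword, each individual certificate is a subword of the output of its own audit.
By induction from the first copy, all copies then behaved correctly.
The last one provides counters modulo $F^l(2)$.

\begin{lemma}[Modules]\label{lem:modules}
For each $i\ge1$ there is a module of growth $A_i$ with variables of order at most $2i+3$.
\end{lemma}
\begin{proof}
For $i=1$, keep three binary numbers of $K$ bits on an audited tape, and increment them by sweeps.
Lemma~\ref{lem:audit} gives both requirements.
Tags have order $3$ and the tape has order $5$.

For $i+1$, simulate a chain of $K$ copies of the module for $i$.
Each cell of an audited tape holds the variables and program point of one copy.
Calls and returns between copies move the head.
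The external counters are used only for the tape, and the order rises by $2$.

The audit consists of the audit of the chain, a fresh letter $\$$, and the audit of the tape.
The certificate has the same form.
Since $\$$ is output exactly once, an output that contains the certificate passes the audit of the tape.
So the chain was simulated faithfully.
Its own certificate then shows that it provided counters modulo $A_i^K(2)=A_{i+1}(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unsafe}]
Write out a chain of $N$ copies of the module of Lemma~\ref{lem:modules}, and let $W$ be its certificate.
The main program initialises the chain.
It then repeatedly outputs a fresh letter $a$ and calls a counter of the last copy, until that overflows.
Finally it audits the chain.
This is a scheme of order $2i+4$ and size $N^{O(1)}$, and its language $\lang$ satisfies
\[
a^lW\in\dc\lang\iff l\le A_{i+1}(N) .
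\]
An NFA with at most $A_{i+1}(N)$ states would repeat a state while reading the letters $a$ of the longest such word.
It would then accept a longer one.

For $i=1$ the bound is $\exp_N(2)$, which is not elementary.
For $i=N$ the size of the scheme is primitive recursive in $N$, while $A_{N+1}(N)$ eventually exceeds every primitive recursive function.
\end{proof}

\section{Conclusions}

Each order of a HOPDA beyond the first adds exactly two exponentials to the size of its downward closure.
Without safety there is no such bound.
The difference is that a scheme can extract individual values from an arbitrarily large set, so an inserted cycle may lose some of them.
In a HOPDA, what a cycle preserves is described by a finite monoid.

Two questions about schemes remain open here.
We do not know whether their downward closures have elementary size at orders $3$ to $5$.
We have also given no upper bound to match Theorem~\ref{thm:unsafe}.

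\end{document}
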